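\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}

\newcommand{\kk}{\mathbb{K}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bL}{\underline{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\title{Limits of arithmetic formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A limit of small arithmetic formulas may need a larger formula. We show
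that over every field the loss is not bounded by any constant factor. The
elementary symmetric polynomial of degree $n-1$ in $n$ variables has border
formula size at most $2n$, and we prove that every formula computing it
exactly has size $\Omega(n\log n/\log\log n)$. No restriction is placed on
the formula, and the bound is optimal up to the factor $\log\log n$.
\end{abstract}

\section{Introduction}

Comparing exact with approximate computation is a basic problem of algebraic
complexity theory. Once the shape of a formula is fixed, the polynomials it
can compute form the image of a polynomial map, whose arguments are the
constants at the leaves. The \emph{formula size} $L(f)$ records the smallest
shape whose image contains $f$. The \emph{border formula size} $\bL(f)$
records the smallest shape whose image has $f$ in its closure. The
\emph{debordering problem} asks how much larger $L$ can be than $\bL$, see
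\cite{BIZ18,DL25}.

The aim of this paper is to prove that the ratio $L/\bL$ is unbounded.

The polynomial we use is easy to describe. In four variables it is
\[
 x_2x_3x_4+x_1x_3x_4+x_1x_2x_4+x_1x_2x_3
 =(x_1+x_2)\,x_3x_4+x_1x_2\,(x_3+x_4).
\]
In general it is the elementary symmetric polynomial
$e_{n-1}=\sum_{i=1}^n\prod_{j\ne i}x_j$. Halving the set of variables
repeatedly, as above, gives a formula with about $n\log n$ leaves. If limits
are allowed, then $2n$ leaves are enough:
\begin{equation}\label{eq:limit}
 \eps^{-1}\Big(\prod_{i=1}^n(x_i+\eps)-\prod_{i=1}^n x_i\Big)
 =e_{n-1}+O(\eps).
\end{equation}
We prove in Theorem~\ref{thm:main} that halving is close to the best exact
method:
\[
 L(e_{n-1})\ \ge\ \frac{n\log n}{50\log\log n}.
\]

Large gaps between exact and border complexity are known for
\emph{restricted} models, such as branching programs of width two
\cite{AW16,BIZ18} and depth three circuits with two summands \cite{Kum20}.
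Much less is known for general models. For determinantal complexity,
Sheshadri \cite{She26} recently obtained a ratio approaching $2$ and left
open whether the gap can be superlinear. For formulas over $\Cc$ we know of
no earlier result that excludes $L=O(\bL)$. Our gap is nearly logarithmic.
It does not decide whether $L$ is bounded by a polynomial in $\bL$, that is,
whether $\mathsf{VF}=\overline{\mathsf{VF}}$.

The proof rests on a property that does not survive a limit. A factor such
as $x_i+\eps$, and indeed any polynomial other than a monomial, vanishes at
a point with nonzero coordinates. We can therefore delete parts of a formula
by substitutions that preserve the form of $e_{n-1}$. What remains is a
polynomial in a small number of sums of Horner type. An argument with
valuations then shows that $\sum_i 1/x_i$ cannot be expressed through so few
of these sums.

The result bears on three subjects.

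\subsection{Geometric complexity theory}

Most lower bounds in algebraic complexity come from an equation that
vanishes on all easy polynomials \cite{Gro15}, and the program of Mulmuley
and Sohoni \cite{MS01} looks for such equations systematically. A bound
found in this way also holds for border complexity. By \eqref{eq:limit},
equations cannot even prove $L(e_{n-1})>2n$ over $\Cc$. Our theorem thus
shows that they can underestimate formula size by an unbounded factor.

\subsection{Symmetric functions}

Chatterjee, Kumar, She and Volk \cite{CKSV22} proved that the elementary
symmetric polynomial of degree $n/10$ needs formulas of size $\Omega(n^2)$.
For degree $n-1$, the superlinear bounds we know of restrict either the
formula or the field. Monotone formulas need $\Omega(n\log n)$ leaves, by the
theorem of Hansel and Krichevskii on threshold functions \cite{Han64,Kri64}.
Mahajan and Tawari \cite{MT16} showed that a sum of read-once formulas
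computing $e_{n-1}$ has at least $n/2$ summands. Over $\mathbb{F}_2$, the
theorem of Hodes and Specker \cite{HS68} on Boolean formulas, in Pudl\'ak's
form \cite{Pud84}, gives $\Omega(n\log\log n)$. This last argument uses the
finiteness of the field. Our bound improves on it and holds over all fields.

\subsection{Symbolic computation}

A circuit can be differentiated at the price of a constant factor in size
\cite{BS83}. This fails for formulas, already for a single directional
derivative of $x_1\cdots x_n$. Similarly, the elimination of divisions
\cite{Str73} cannot be carried out for formulas at the price of a constant
factor.

\medskip
Section~\ref{sec:prelim} fixes the notation. In Section~\ref{sec:read} we
study formulas in which every variable occurs few times.
Section~\ref{sec:main} deduces the gap between $L$ and $\bL$, and
Section~\ref{sec:examples} contains examples. One lemma on Laurent
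polynomials is proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

Let $\kk$ be a field. Logarithms are taken to base $2$. A \emph{formula} over
$\kk$ is a rooted binary tree whose inner vertices are labeled $+$ or
$\times$, and whose leaves are labeled by variables or by elements of $\kk$.
Its \emph{size} is the number of leaves labeled by variables. All vertices,
leaves included, are called \emph{gates}.

A gate $g$ computes a polynomial $[g]$. We write $r_i(g)$ for the number of
leaves labeled $x_i$ in the subformula rooted at $g$, and we put
$I(g)=\{i : r_i(g)>0\}$. The degree of $[g]$ in $x_i$ is at most $r_i(g)$.
For the root we write simply $r_i$. A formula is \emph{read-$R$} if
$r_i\le R$ for all $i$.

\begin{definition}
The \emph{formula size} $L(f)$ is the least size of a formula over $\kk$
that computes $f$. The \emph{border formula size} $\bL(f)$ is the least size
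of a formula over $\kk(\eps)$ that computes an element of
$f+\eps\,\kk[\eps,x_1,\dots,x_n]$.
\end{definition}

Over $\Cc$ this agrees with the definition by closures, see
\cite{Bur04,BIZ18}. A formula over $\kk$ is also a formula over the algebraic
closure of $\kk$. In proving lower bounds we therefore assume that $\kk$ is
algebraically closed.

For a finite index set $J$ we write $x^J=\prod_{j\in J}x_j$, and we denote
the standard basis of $\Zz^J$ by $\one_j$, $j\in J$. The set of exponents of
a Laurent polynomial $G$ is $\supp G\subset\Zz^J$. A subgroup
$\Lambda\subset\Zz^J$ is \emph{saturated} if $\Zz^J/\Lambda$ is torsion free.

\subsection{From small formulas to read-$R$ formulas}\label{sec:reduce}

We enlarge $e_{n-1}$ to a family that is stable under substitutions.

\begin{definition}
A polynomial is \emph{$I$-admissible} if it has the form
\[
 x^I\Big(c+\sum_{i\in I}\frac{c_i}{x_i}\Big),
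 \qquad c\in\kk,\quad c_i\in\kk\setminus\{0\}.
\]
\end{definition}

Substituting $x_j=\alpha\neq0$ replaces $c$ by $\alpha c+c_j$ and each other
$c_i$ by $\alpha c_i$. The result is $(I\setminus\{j\})$-admissible.

Suppose that $n\ge2$ and that $e_{n-1}$ has a formula of size $s$. Then
$s\ge n$, and at most $n/2$ variables label more than $2s/n$ leaves. Set
these variables to $1$. We obtain a read-$R$ formula for an $I$-admissible
polynomial, where
\begin{equation}\label{eq:reduce}
 R=\lfloor 2s/n\rfloor\quad\text{and}\quad |I|\ge n/2.
\end{equation}

\section{Read-$R$ formulas}\label{sec:read}

In this section we show that an admissible polynomial with a read-$R$
formula has at most $R^{O(R)}$ variables. We first treat polynomials in a few
sums of a special kind, and then reduce an arbitrary formula to this case.
Throughout, $R$ and $K$ are positive integers.

\subsection{Horner sums}

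The following definition describes what can be built by repeatedly
multiplying by a variable or adding a polynomial in one variable.

\begin{definition}\label{def:horner}
Let $j_1j_2\cdots j_\ell$ be a word with letters in $J$. Choose vectors
$m_0=0,m_1,\dots,m_\ell$ with $m_s-m_{s-1}\in\{0,\one_{j_s}\}$, choose
integers $d_1,\dots,d_\ell\ge1$, and put
\[
 a_s=m_{s-1}+d_s\one_{j_s}.
\]
A $\kk$-linear combination of $1,x^{a_1},\dots,x^{a_\ell}$ is a \emph{Horner
sum} along this word. We regard the word and these choices as part of the
sum, and we call $a_s$ its \emph{exponent in position $s$}. A family of
Horner sums has \emph{multiplicity at most $R$} if every $j\in J$ occurs at
most $R$ times in all their words together.
\end{definition}

For instance, $x_1+\dots+x_n$, $x_1\cdots x_n$ and
$x_1+x_1x_2+\dots+x_1\cdots x_n$ are Horner sums along the word
$12\cdots n$.

For a Laurent polynomial $G$ let
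$\nabla G=(x_j\,\partial G/\partial x_j)_{j\in J}$. The next lemma says that
a dependence among a few such gradients forces coincidences among the
exponents, modulo a subgroup of small rank. Algebraic dependence has been
used in formula lower bounds since Kalorkoti \cite{Kal85}.

\begin{lemma}\label{lem:lattice}
Let $G_0,\dots,G_K$ be Laurent polynomials in $x_j$, $j\in J$. Assume that
$\nabla G_0$ lies in the span of $\nabla G_1,\dots,\nabla G_K$ over the field
of rational functions. Put $S=\bigcup_{b=0}^K\supp G_b$ and let $q\ge1$ be an
integer. Then there is a saturated subgroup $\Lambda\subset\Zz^J$ of rank at
most $qK$ such that the set
\[
 S_\Lambda=\supp G_0\ \setminus\ \bigcup_{b=1}^K(\supp G_b+\Lambda)
\]
spans a subspace of dimension at most $|S|/q$ in
$(\Zz^J/\Lambda)\otimes\kk$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app}.
\end{proof}

For Horner sums, few coincidences with the exponents $-\one_i$ are possible.

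\begin{lemma}\label{lem:cover}
Consider $K$ Horner sums of multiplicity at most $R$ and a subgroup
$\Lambda\subset\Zz^J$. Call $i\in J$ \emph{covered} if $a+\one_i\in\Lambda$,
where $a$ is the exponent in some position of one of the sums. Then at most
$2K+4(R+1)\rk\Lambda$ indices are covered.
\end{lemma}

\begin{proof}
Let $c$ be the number of covered indices. For each of them choose a sum and a
position $s$ such that $\lambda_i:=a_s+\one_i\in\Lambda$. For each sum, list
the indices assigned to it in order of position, breaking ties arbitrarily.
If $i$ comes before $i'$ in a list, with positions $s\le s'$, then
\begin{equation}\label{eq:diff}
 \lambda_{i'}-\lambda_i=(m_{s'-1}-m_{s-1})+d_{s'}\one_{j_{s'}}+\one_{i'}
 -d_s\one_{j_s}-\one_i .
\end{equation}
The coordinate $i'$ of this vector is positive unless $i'=j_s$. Hence three
indices in one list never have the same vector $\lambda$, so two consecutive
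differences of neighbors are never both zero. A list of length $p$ thus
gives at least $p/2-1$ nonzero differences of neighbors. All lists together
give at least $c/2-K$, and each of these differences lies in $\Lambda$.

If $s=s'$, the vector \eqref{eq:diff} is supported on $\{i,i'\}$. If $s<s'$,
it is supported on $\{i,i'\}\cup\{j_s,\dots,j_{s'}\}$. An index belongs to at
most two pairs of neighbors. A position belongs to at most two of the
intervals $[s,s']$ with $s<s'$ that come from neighbors. So every coordinate
is nonzero in at most $2R+2$ of our differences.

Pick a nonzero difference and a coordinate in its support, discard all
differences that are nonzero in this coordinate, and repeat. The vectors
picked form a triangular system, so they are linearly independent. Therefore
$\rk\Lambda\ge(c/2-K)/(2R+2)$.
\end{proof}

\begin{proposition}\label{prop:horner}
Let $G_1,\dots,G_K$ be Horner sums with letters in $J$, of multiplicity at
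most $R$. If the algebra $\kk[G_1,\dots,G_K]$ contains a $J$-admissible
polynomial, then $|J|\le320R^2K$.
\end{proposition}

\begin{proof}
We may assume that $J$ is not empty and that the $G_b$ have no constant
terms. Write the admissible polynomial as $x^J(c+G_0)$ with
$G_0=\sum_{i\in J}c_ix_i^{-1}$. Put $G_{K+1}=x^J$, which is a Horner sum
along any word listing $J$ once. The family $G_1,\dots,G_{K+1}$ has
multiplicity at most $R+1$. Since $G_0$ is a rational function of this
family, the chain rule shows that $\nabla G_0$ lies in the span of
$\nabla G_1,\dots,\nabla G_{K+1}$.

The supports of $G_0,\dots,G_{K+1}$ have at most $(R+2)|J|$ elements in
total. Apply Lemma~\ref{lem:lattice} with $q=2(R+2)$. It gives a saturated
subgroup $\Lambda$ of rank
\[
 \rho\le2(R+2)(K+1)
\]
such that $S_\Lambda$ spans a space of dimension at most $|J|/2$ in
$(\Zz^J/\Lambda)\otimes\kk$.

If $i$ is not covered with respect to $G_1,\dots,G_{K+1}$ and $\Lambda$, then
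$-\one_i\in S_\Lambda$. The kernel of $\kk^J\to(\Zz^J/\Lambda)\otimes\kk$ has
dimension $\rho$, so at most $|J|/2+\rho$ indices are not covered. By
Lemma~\ref{lem:cover}, at most $2(K+1)+4(R+2)\rho$ indices are covered.
Adding the two bounds gives
\[
 |J|\le4(K+1)+(8R+18)\rho\le(K+1)(16R^2+68R+76)\le320R^2K.\qedhere
\]
\end{proof}

\subsection{Extremal formulas}

We now simplify a formula by substitutions. Fixing variables in order to
delete other leaves is a classical device in Boolean complexity
\cite{Sub61,FMP82}, and factors of read-once formulas are set to zero in
\cite{MT16}. We measure progress by a sum of the type that appears in
Hansel's lemma \cite{Han64}.

Fix a finite set $I_0$ such that some $I_0$-admissible polynomial has a
read-$R$ formula. Consider all subsets $I\subset I_0$, together with all
read-$R$ formulas in the variables $x_i$, $i\in I$, that compute an
$I$-admissible polynomial. The quantity
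\[
 W=\sum_{i\in I}5^{-r_i}
\]
takes finitely many values. Choose $I$ and a formula for which it is largest.
In particular,
\begin{equation}\label{eq:W}
 W\ge5^{-R}|I_0|.
\end{equation}

Call a gate \emph{monomial} if it computes $cx^m$ with $c\ne0$, where $m=0$
is allowed. A monomial gate is \emph{maximal} if no gate above it is
monomial. Replace the subformula at each maximal monomial gate by a plain
product of the constant $c$ and of variables. No $r_i$ increases, so $W$ is
still largest. After this replacement:
\begin{itemize}
 \item no sum gate is monomial;
 \item every gate above a non-monomial gate is non-monomial.
\end{itemize}
We call the resulting formula \emph{extremal} and keep it fixed. The
\emph{weight} of a set $A\subset I$ is $w(A)=\sum_{i\in A}5^{-r_i}$, and the
weight of a gate is $w(g)=w(I(g))$. Weights do not decrease toward the root.
If the subformulas at $g_1,\dots,g_p$ are pairwise disjoint, then
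\begin{equation}\label{eq:disjoint}
 w(g_1)+\dots+w(g_p)\le RW.
\end{equation}

\begin{lemma}\label{lem:kill}
Let $u$ be a product gate with children $g$ and $h$, where $g$ is not
monomial. Then $w(I(h)\setminus I(g))\le\frac14w(g)$. In particular,
$w(g)\ge\frac45w(u)$.
\end{lemma}

\begin{proof}
The polynomial $[g]$ is not a unit of the ring
$\kk[x_i^{\pm1}:i\in I(g)]$. By the Nullstellensatz, it vanishes for some
nonzero values of these variables. (If $I(g)$ is empty, then $[g]=0$
already.) Substitute these values throughout the formula, and replace the
subformula at $u$ by the constant $0$.

The new formula is read-$R$ and computes an $(I\setminus I(g))$-admissible
polynomial. Every index in $I(h)\setminus I(g)$ has lost a leaf, so its
weight has been multiplied by at least $5$. No other remaining index has lost
weight. As $W$ is largest,
\[
 W\ge W-w(g)+4\,w(I(h)\setminus I(g)).\qedhere
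\]
\end{proof}

\begin{definition}\label{def:marked}
A gate $u$ is \emph{marked}, with \emph{marking set} $D(u)$, in the following
three cases.
\begin{enumerate}
 \item[(a)] It is a product of two non-monomial gates. Then $D(u)=I(u)$.
 \item[(b)] It is a product of a non-monomial gate and a monomial gate $h$.
 Then $D(u)=I(h)$.
 \item[(c)] It is a monomial child of a sum gate. Then $D(u)=I(u)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:marked}
The sum of $w(D(u))$ over all marked gates $u$ is at most $3RW$.
\end{lemma}

\begin{proof}
Let $u$ be of type (a), with children $g$ and $h$. Applying
Lemma~\ref{lem:kill} to both children gives
\[
 w(I(g)\cap I(h))\ge w(u)-\tfrac14w(g)-\tfrac14w(h)\ge\tfrac12w(u).
\]
For a given $i$, fewer than $R$ gates have a leaf labeled $x_i$ in the
subformulas at both children. So the gates of type (a) contribute at most
$2RW$.

The gates $h$ in (b) and the gates $u$ in (c) are distinct maximal monomial
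gates. By \eqref{eq:disjoint}, these two types contribute at most $RW$.
\end{proof}

\subsection{From an extremal formula to Horner sums}

Lemma~\ref{lem:marked} lets us find a long range of weights in which few
variables take part in a multiplication. We will fix most of the variables,
in such a way that gates below this range depend on one variable and gates
within it only add. Above the range the formula branches rarely, and its
unbranched paths compute Horner sums.

Put $Q=(11R)^4$ and assume in this subsection that
\begin{equation}\label{eq:assume}
 W>Q^{6R}.
\end{equation}
Then $|I|\ge2$. So the output is not a monomial and depends on every $x_i$
with $i\in I$, and the root has weight $W$.

The $6R$ intervals $(Q^p,Q^{p+1}]$ with $0\le p<6R$ are disjoint. By
Lemma~\ref{lem:marked}, one of them, say $(t,T]$, satisfies
\begin{equation}\label{eq:window}
 \sum_{u\text{ marked},\ t<w(u)\le T}w(D(u))\le W/2.
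\end{equation}
A gate is \emph{small} if its weight is at most $t$, \emph{large} if its
weight exceeds $T$, and \emph{medium} otherwise. All leaves are small, and
the root is large.

\begin{lemma}\label{lem:J}
There is a set $J\subset I$ with $|J|\ge W/(2Rt)$ such that
\begin{enumerate}
 \item $J\cap D(u)=\emptyset$ for every medium marked gate $u$;
 \item $|J\cap I(g)|\le1$ for every small gate $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:window}, the indices allowed by the first condition have total
weight at least $W/2$. Pick one of them, say $i$, and put it in $J$. Discard
$i$ and all indices that occur together with $i$ in a small gate, and repeat.
Each leaf labeled $x_i$ has a unique highest small gate on its path to the
root. One step therefore discards weight at most $Rt$.
\end{proof}

Fix such a set $J$. For a gate $g$, let $\bar g$ be the polynomial obtained
from $[g]$ by setting $x_i=1$ for all $i\notin J$. The words monomial,
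marked, small, medium and large continue to refer to the original gates. We
call a polynomial \emph{separated} if it is a sum of polynomials in one
variable each.

\begin{lemma}\label{lem:separated}
Let $g$ be a gate that is not large. If $g$ is non-monomial, or if $g$ is a
child of a sum gate, then $\bar g$ is separated.
\end{lemma}

\begin{proof}
We use induction from the leaves. If $g$ is small, then $\bar g$ involves at
most one variable. If $g$ is a medium sum gate, the claim holds for both
children and hence for $g$. In all other cases $g$ is medium and marked. For
types (a) and (c), the polynomial $\bar g$ is constant. For type (b), the
monomial child becomes a constant and the claim holds for the other child.
\end{proof}

\begin{proposition}\label{prop:reduction}
There are $K\le4RW/T$ Horner sums with letters in $J$, of multiplicity at
most $2R$, which generate an algebra containing a $J$-admissible polynomial.
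\end{proposition}

\begin{proof}
Let $\ct$ consist of the root, the large children of sum gates, and the
non-monomial children of large product gates. Every large non-monomial gate
lies in $\ct$. The parent of a gate in $\ct$ is large and non-monomial, so
$\ct$ is a subtree containing the root. By Lemma~\ref{lem:kill}, every gate
of $\ct$ has weight more than $\frac45T$. By \eqref{eq:disjoint}, the number
$\kappa$ of leaves of $\ct$ satisfies $\kappa\le 5RW/(4T)$.

We describe the gates $g\in\ct$ with fewer than two children in $\ct$.
\begin{itemize}
 \item Suppose that exactly one child of $g$ lies in $\ct$, and call the
 other child $h$ the \emph{side gate}. If $g$ is a sum gate, then $h$ is not
 large, so $\bar h$ is separated by Lemma~\ref{lem:separated}. If $g$ is a
 product gate, then $h$ is monomial.
 \item Suppose that $g$ is a leaf of $\ct$ and is not monomial. Then either
 $g$ is not large, or $g$ is a sum of two gates that are not large. In both
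 cases $\bar g$ is separated by Lemma~\ref{lem:separated}.
\end{itemize}

Partition $\ct$ into maximal descending paths $g_0,\dots,g_p$ in which
$g_{k+1}$ is the only child of $g_k$ in $\ct$. There are $\kappa$ paths that
end in a leaf of $\ct$, and $\kappa-1$ paths that end in a gate with two
children in $\ct$.

Going down one such path, we build a word and an identity
\[
 \bar g_0=G+c\,x^{m}\,\bar g_k,\qquad c\in\kk,
\]
where $G$ is a Horner sum along the word and $m$ is the last of the vectors
$m_s$ of Definition~\ref{def:horner}. We keep the property that $m$ is either
$0$ or one of the exponents $a_s$. For $k=0$ take the empty word, $G=0$,
$c=1$ and $m=0$. Let $h$ be the side gate of $g_k$.
\begin{itemize}
 \item If $g_k$ is a product gate, append one letter $j$ for each factor
 $x_j$ of the monomial $\bar h$. For these letters take $d_s=1$ and
 $m_s=m_{s-1}+\one_{j}$, so that $m_s=a_s$. Multiply $c$ by the coefficient
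 of $\bar h$.
 \item If $g_k$ is a sum gate, append $r_j(h)$ letters $j$ for each
 $j\in J$. For these letters take $d_s=1,\dots,r_j(h)$ in turn and
 $m_s=m_{s-1}$. Since $\bar h$ is separated, $G+cx^m\bar h$ is a Horner sum
 along the longer word. It becomes the new $G$.
\end{itemize}

If $g_p$ is a leaf of $\ct$, then $\bar g_p$ is a monomial or is separated.
We append letters for $g_p$ in the same way and find that $\bar g_0$ is
itself a Horner sum. We keep this one sum. If $g_p$ has two children in
$\ct$, we keep the two Horner sums $G$ and $x^m$. In this case both children
of $g_p$ are first gates of other paths.

By induction from the leaves of $\ct$, the algebra generated by the sums we
have kept contains $\bar g_0$ for every path. For the path starting at the
root, $\bar g_0$ is $J$-admissible. The number of sums is
$K=3\kappa-2\le4RW/T$. Finally, the subformulas at the side gates and at the
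leaves of $\ct$ are pairwise disjoint. Hence every $j\in J$ occurs at most
$R$ times in the words, and every word is used for at most two sums.
\end{proof}

\subsection{The bound on the number of variables}

\begin{theorem}\label{thm:read}
If an $I_0$-admissible polynomial has a read-$R$ formula, then
$|I_0|\le(12R)^{24R}$.
\end{theorem}

\begin{proof}
Pass to an extremal formula and suppose that \eqref{eq:assume} holds. By
Lemma~\ref{lem:J}, Proposition~\ref{prop:reduction} and
Proposition~\ref{prop:horner},
\[
 \frac{W}{2Rt}\le|J|\le320\,(2R)^2\cdot\frac{4RW}{T}.
\]
This gives $Q=T/t\le10240R^4$, whereas $Q=14641R^4$. Hence $W\le Q^{6R}$. By
\eqref{eq:W},
\[
 |I_0|\le5^R(11R)^{24R}\le(12R)^{24R}.\qedhere
\]
\end{proof}

\section{The elementary symmetric polynomial of degree $n-1$}\label{sec:main}

The strongest asymptotic form of debordering would be a positive answer to
the following question.

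\begin{question}
Is there a constant $C$ such that $L(f)\le C\cdot\bL(f)$ for every polynomial
$f$?
\end{question}

The answer is negative. For the upper bound on $\bL$ we move the constants of
a formula along a curve, toward a point where the formula computes zero, and
rescale the output. This way of producing points in the closure of an image
is standard. It is used for tensor rank in \cite{BCRL79} and for matrix
product states in \cite[Section~4]{HMS18}.

\begin{theorem}\label{thm:main}
Over every field and for every $n\ge4$,
\[
 \bL(e_{n-1})\le2n
 \qquad\text{and}\qquad
 \frac{n\log n}{50\log\log n}\le L(e_{n-1})\le n\lceil\log n\rceil .
\]
In particular, the ratio $L/\bL$ is unbounded.
\end{theorem}

\begin{proof}
The bound on $\bL$ is \eqref{eq:limit}.

For the upper bound on $L$, put $f_A=\sum_{i\in A}x^{A\setminus\{i\}}$. Then
$f_A=1$ if $|A|=1$, and
\[
 f_{A\cup B}=f_A\,x^B+x^Af_B
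\]
for disjoint sets $A$ and $B$. Splitting as evenly as possible takes
$\lceil\log n\rceil$ rounds, and each round uses every variable at most once.

For the lower bound, let $s=L(e_{n-1})$ and suppose that
$s<n\log n/(50\log\log n)$. Since $s\ge n$ and $\log\log n\ge1$, we have
$\log n>50$. The integer $R$ of \eqref{eq:reduce} satisfies
$R<\log n/(25\log\log n)$, and in particular $12R\le\log n$. By
Section~\ref{sec:reduce} and Theorem~\ref{thm:read},
\[
 \log n-1\le24R\log(12R)\le\tfrac{24}{25}\log n .
\]
Thus $\log n\le25$, a contradiction.
\end{proof}

\begin{remark}
The proof cannot apply to limits, and Lemma~\ref{lem:kill} is where it stops.
The first product in \eqref{eq:limit} is deleted by the substitution
$x_1=-\eps$. In the limit this becomes $x_1=0$, which does not preserve
admissibility.
\end{remark}

We do not know whether the factor $\log\log n$ can be removed. It arises
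because the ratio $T/t$ has to be a power of $R$.

The gap persists for the elementary symmetric polynomials $e_{n-k}$ in $n$
variables as long as $k=o(\log n/\log\log n)$.

\begin{theorem}\label{thm:general}
Let $n\ge6$ and $1\le k\le n/2$, and let $\kk$ have more than $k$ elements.
Then $\bL(e_{n-k})\le(k+1)n$ and $L(e_{n-k})=\Omega(n\log n/\log\log n)$,
with an absolute implied constant.
\end{theorem}

\begin{proof}
The upper bound is border interpolation, as in \cite{DL25}. Choose distinct
$\alpha_0,\dots,\alpha_k\in\kk$. By Vandermonde's determinant there are
$\beta_0,\dots,\beta_k\in\kk$ such that $\sum_l\beta_l\alpha_l^j$ equals $0$
for $0\le j<k$ and equals $1$ for $j=k$. Then
\[
 \eps^{-k}\sum_{l=0}^k\beta_l\prod_{i=1}^n(x_i+\alpha_l\eps)
 =e_{n-k}+O(\eps).
\]
For the lower bound, set $k-1$ variables to zero. This leaves the elementary
symmetric polynomial of degree $n-k$ in $n-k+1>n/2$ variables, to which
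Theorem~\ref{thm:main} applies.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Derivatives, homogeneous parts and divisions}

We have
\[
 e_{n-1}=\Big(\sum_{i=1}^n\frac{\partial}{\partial x_i}\Big)(x_1\cdots x_n)
 =x_1\cdots x_n\Big(\frac1{x_1}+\dots+\frac1{x_n}\Big).
\]
Moreover, $e_{n-1}$ is the homogeneous part of highest degree of
$\prod_i(x_i+1)-\prod_ix_i$. By Theorem~\ref{thm:main}, each of the following
operations can therefore raise the size of a formula from $s$ to
$\Omega(s\log s/\log\log s)$: taking one directional derivative, eliminating
divisions, and taking the leading form.

\subsection{A product of two Horner sums}

Consider
\[
 \Big(\sum_{i=1}^nx_1\cdots x_{i-1}\Big)
 \Big(\sum_{j=1}^nx_{j+1}\cdots x_n\Big).
\]
Horner's rule gives a read-$2$ formula for this product, in which every
product gate other than the root has a monomial child. The terms with $i=j$
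are exactly the monomials of $e_{n-1}$. So all the required monomials can be
produced very cheaply, and the counting that proves the monotone bound does
not extend to general formulas. The cost lies in cancelling the terms with
$i\ne j$. By Proposition~\ref{prop:horner}, doing so with Horner sums of
bounded multiplicity takes $\Omega(n)$ of them.

\appendix

\section{Laurent polynomials with dependent gradients}\label{app}

We keep the notation of Lemma~\ref{lem:lattice} and put
$E=\kk(x_j:j\in J)$. By assumption there are $H_0,\dots,H_K\in E$ with
$H_0=1$ and
\begin{equation}\label{eq:relation}
 \sum_{b=0}^KH_b\nabla G_b=0\quad\text{in }\Zz^J\otimes E.
\end{equation}
For a saturated subgroup $\Lambda$, let $N(\Lambda)$ be the number of cosets
of $\Lambda$ that meet $S$. Let $d(\Lambda)$ be the dimension of the span of
$S_\Lambda$ in $(\Zz^J/\Lambda)\otimes\kk$.

\begin{lemma}\label{lem:step}
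Every saturated subgroup $\Lambda$ is contained in a saturated subgroup
$\Lambda'$ with
\[
 \rk\Lambda'\le\rk\Lambda+K
 \qquad\text{and}\qquad
 N(\Lambda')\le N(\Lambda)-d(\Lambda).
\]
\end{lemma}

\begin{proof}
Choose a splitting $\Zz^J=\Lambda\oplus A$ and a lexicographic order on the
free abelian group $A$. Let $F\subset E$ be the field generated over $\kk$ by
the monomials $x^\lambda$ with $\lambda\in\Lambda$. Then $E$ is the field of
fractions of the Laurent polynomial ring $F[A]$. Taking the least exponent
defines a valuation
\[
 \nu:E\setminus\{0\}\to A
\]
that is trivial on $F$ and satisfies $\nu(x^a)=a$ for $a\in A$. We use one
standard property: if a sum of nonzero elements vanishes, then the least
valuation of its terms is attained at least twice.

Let $U$ be the $F$-span of $H_0,\dots,H_K$. Elements with distinct valuations
are linearly independent over $F$. So $\nu$ takes at most $K+1$ values on
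$U\setminus\{0\}$, and one of them is $\nu(H_0)=0$. Let $\Lambda'$ be the
smallest saturated subgroup that contains $\Lambda$ and these values. Its
rank is at most $\rk\Lambda+K$.

Write $G_b=\sum_{a\in A}g_{b,a}x^a$ with $g_{b,a}\in F$, and put
\[
 \gamma_a=x^a\sum_{b=0}^Kg_{b,a}H_b\ \in\ x^aU,
 \qquad B=\{a\in A:\gamma_a\ne0\}.
\]
The cosets $a+\Lambda$ with $a\in B$ all meet $S$. If $a$ is the projection
of an element of $S_\Lambda$, then $\gamma_a=g_{0,a}x^a\ne0$. Hence $B$ spans
a subspace of dimension at least $d(\Lambda)$ in $A\otimes\kk$. Since
$\nabla x^m=m\otimes x^m$, projecting \eqref{eq:relation} to $A\otimes E$
gives
\begin{equation}\label{eq:projected}
 \sum_{a\in B}a\otimes\gamma_a=0.
\end{equation}

Partition $B$ into nonempty classes $B_1,\dots,B_p$ according to the value of
$\nu(\gamma_a)$, in increasing order. If $a$ and $a'$ lie in the same class,
then $a-a'$ is a difference of two values of $\nu$ on $U\setminus\{0\}$. So
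each class lies in a single coset of $\Lambda'$, and
\begin{equation}\label{eq:merge}
 N(\Lambda')\le N(\Lambda)-\sum_{k=1}^p(|B_k|-1).
\end{equation}

Let $V_k$ be the span of $B_1\cup\dots\cup B_k$ in $A\otimes\kk$, with
$V_0=0$. We claim that the elements of $B_k$ are linearly dependent modulo
$V_{k-1}$. Otherwise there is a linear form $\varphi$ on $A\otimes\kk$ that
vanishes on $V_{k-1}$ and is nonzero on exactly one element of $B_k$. By
\eqref{eq:projected} we have $\sum_{a\in B}\varphi(a)\gamma_a=0$. But exactly
one nonzero term of this sum has the least valuation, which is impossible.

The claim gives $|B_k|-1\ge\dim V_k-\dim V_{k-1}$. The sum in
\eqref{eq:merge} is therefore at least $\dim V_p\ge d(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
Start with $\Lambda_0=0$ and apply Lemma~\ref{lem:step} $q$ times. We obtain
saturated subgroups $\Lambda_0\subset\dots\subset\Lambda_q$ of rank at most
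$qK$, with
\[
 d(\Lambda_0)+\dots+d(\Lambda_{q-1})\le N(\Lambda_0)-N(\Lambda_q)\le|S|.
\]
One of the terms on the left is at most $|S|/q$.
\end{proof}

\end{document}
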